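\documentclass{amsart}

\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\def\BA{{\mathbb{A}}}
\def\BC{{\mathbb{C}}}
\def\BQ{{\mathbb{Q}}}
\def\BR{{\mathbb{R}}}
\def\BZ{{\mathbb{Z}}}
\def\bG{{\mathbf{G}}}
\def\bB{{\mathbf{B}}}
\def\bK{{\mathbf{K}}}
\def\fb{{\mathfrak{b}}}
\def\fg{{\mathfrak{g}}}
\def\fl{{\mathfrak{l}}}
\def\fm{{\mathfrak{m}}}
\def\fp{{\mathfrak{p}}}
\def\ft{{\mathfrak{t}}}
\def\fsl{{\mathfrak{sl}}}
\def\CA{{\mathcal{A}}}
\def\CB{{\mathcal{B}}}
\def\CC{{\mathcal{C}}}
\def\CE{{\mathcal{E}}}
\def\CM{{\mathcal{M}}}
\def\CS{{\mathcal{S}}}
\def\CU{{\mathcal{U}}}
\def\CX{{\mathcal{X}}}
\def\CY{{\mathcal{Y}}}
\def\oCS{{\mathring{\mathcal{S}}}}
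\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Linear relations between Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all linear relations between the derivatives of the unramified Borel Eisenstein series of a split reductive group over $\BQ$. Besides the functional equations, there is one family of relations for each nilpotent orbit of the dual group, governed by the zeros of the Riemann zeta function. As applications, we show that the generating series of the spherical Hall algebra of $\overline{\mathrm{Spec}\,\BZ}$ obey only quadratic and cubic relations, and we find exactly where multiplicity one fails for Eisenstein eigenforms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
\label{sub:eis}

Fix a split connected reductive group $\bG$ over $\BQ$, a Borel subgroup $\bB$, and the standard maximal compact subgroup $\bK \subset \bG(\BA)$. Let $G$ be the complex dual group, with maximal torus $T$, Lie algebras $\ft \subset \fg$, roots $\Delta \supset \Delta_+$ and Weyl group $W$. The unramified Borel Eisenstein series is the meromorphic continuation in $\lambda \in \ft$ of
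$$
E(g,\lambda) = \sum_{\gamma \in \bB(\BQ) \backslash \bG(\BQ)} e^{\langle \lambda + \delta, H(\gamma g) \rangle}
$$
where $H : \bG(\BA) \rightarrow \ft_\BR^*$ is the Iwasawa projection and $\delta$ is half the sum of the positive roots of $\bG$. Let
$$
\Xi(s) = s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s)
$$
and write $m(s)$ for the order of vanishing of this entire function at $s$. We will use the classical facts
\begin{equation}
\label{eqn:xi}
\Xi(s) = \Xi(1-s), \qquad \Xi(\rho) = 0 \ \Rightarrow \ 0 < \re \rho < 1 \text{ and } \im \rho \neq 0
\end{equation}
Neither the Riemann hypothesis nor the simplicity of the zeros will be assumed. The completed series
\begin{equation}
\label{eqn:completed}
\CE(g,\lambda) = E(g,\lambda) \prod_{\alpha \in \Delta_+} c(\alpha(\lambda)), \qquad \text{where} \quad c(x) = \frac {x-1}x \cdot \Xi(1+x)
\end{equation}
is entire and $W$-invariant in $\lambda$ (see Proposition \ref{prop:constant term}).

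\medskip

\noindent In this paper, a \textbf{distribution} on an affine space is a finite linear combination of partial derivatives, evaluated at various points. Any distribution $\ell$ on $\ft$ produces an automorphic form $\ell(\CE)$. By Franke's theorem (\cite{F}), these are all the $\bK$-invariant automorphic forms with cuspidal support on $\bB$. We call $\ell$ a \textbf{relation} if $\ell(\CE) = 0$. Thus Franke's theorem gives generators for a space of automorphic forms, and our goal is to give all the relations.

\subsection{}

For $GL_n$ over a function field, this problem goes back to Kapranov (\cite{K}). He read the functional equations as quadratic relations in the Hall algebra of a curve, which raised the question of finding the relations of higher degree. They were found in \cite{S,Fr} for elliptic curves, and in \cite{NSS} for absolutely cuspidal data on an arbitrary curve.

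\medskip

\noindent Over $\BQ$, the problem was taken up by Kapranov, Schiffmann and Vasserot (\cite{KSV}). The spherical Hall algebra of $\overline{\mathrm{Spec}\,\BZ}$ has a generating series $\mathfrak{E}(s)$, and the product $\mathfrak{E}(s_1)\dots\mathfrak{E}(s_n)$ is the Eisenstein series of $GL_n$. They described the quadratic relations, and identified the space of cubic relations with a space spanned by the zeros of $\Xi$. To our knowledge, the relations in degree $n \geq 4$ were not determined, nor were the relations for the other groups of higher rank.

\subsection{}
\label{sub:strings}

Our approach comes from Negu\c{t}'s presentation of quantum loop groups in \cite{N}. There, the relations are the linear functionals which cut out a shuffle algebra. To find them, one specializes the variables to progressions that are aligned at their midpoints, and asks for the specialization to vanish to a prescribed order, which may exceed 1. The observation behind the present paper is that midpoint-aligned progressions make sense for every root system: they are the points $\frac h2 + \nu$, where $(e,h,f)$ is an $\fsl_2$-triple and $\nu$ commutes with it.

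\begin{definition}
\label{def:aligned}

An $\fsl_2$-triple $(e,h,f)$ in $\fg$, possibly zero, is called \textbf{aligned} if $h \in \ft$ and $\ft_e = \{x \in \ft \ | \ [x,e] = 0\}$ is a Cartan subalgebra of the centralizer of the triple. Its \textbf{string space} is
$$
\Sigma_e = \frac h2 + \ft_e \subset \ft
$$

\end{definition}

\noindent Every nilpotent orbit gives rise to one $W$-orbit of string spaces, so there are finitely many of them. The $(-1)$-eigenspace of $h$ in $\fg$ has the $\ft_e$-invariant symplectic form $(e,[\cdot,\cdot])$. Hence the roots with $\alpha(h) = -1$ can be grouped into pairs with opposite restrictions to $\ft_e$. Let $\Delta_e$ consist of one root from each pair, together with all roots such that $\alpha(h) \leq -2$, and set
\begin{equation}
\label{eqn:def d}
D_e(\lambda) = \prod_{\alpha \in \Delta_e} \Xi(1+\alpha(\lambda)), \qquad \lambda \in \Sigma_e
\end{equation}
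This does not depend on any choices, because $\Xi(\frac 12 + x)$ is even.

\begin{theorem}
\label{thm:main}

The space of relations is spanned by

\begin{itemize}[leftmargin=*]

\item the \textbf{functional equations} $\ell - w\ell$, for all distributions $\ell$ and all $w \in W$;

\item the \textbf{string relations}, i.e. the distributions on $\Sigma_e$ which annihilate every holomorphic multiple of $D_e$, for all aligned triples $(e,h,f)$.

\end{itemize}

\end{theorem}

\noindent In other words, $\CE$ is $W$-invariant, its restriction to each $\Sigma_e$ is divisible by $D_e$, and it satisfies no other linear identity with finite support in $\lambda$.

\subsection{}

In type $A$, the minimal nilpotent orbit accounts for all the string relations. This answers the question left by \cite{KSV}, for linear relations between the products $\mathfrak{E}(s_1)\dots\mathfrak{E}(s_n)$ and their derivatives: nothing new occurs in degree $n \geq 4$.

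\begin{theorem}
\label{thm:gl}

For $\bG = GL_n$, every relation is a linear combination of functional equations, and of derivatives in $s,s_4,\dots,s_n$ of the identities
\begin{equation}
\label{eqn:cubic}
\frac {\partial^k \CE}{\partial s_3^k} (g; s+1,s,s+\rho,s_4,\dots,s_n) = 0, \qquad \Xi(\rho) = 0, \quad 0 \leq k < m(\rho)
\end{equation}

\end{theorem}

\noindent The analogous statement is false in general. In Subsection \ref{sub:d4}, we give a relation in type $D_4$ which is only seen by the nilpotent orbit $3A_1$. It plays the same role as the zig-zags of higher multiplicity in \cite{N}.

\subsection{}

Let $\CA_\lambda$ be the span of all derivatives of $\CE$ at a given point $\lambda$. We say that $\lambda$ lies on a \textbf{wheel} if there are three roots with sum 0 whose values at $\lambda$ are
$$
1, \quad \rho-1, \quad -\rho
$$
for some zero $\rho$ of $\Xi$.

\begin{theorem}
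\label{thm:mult}

We have $\CE(\cdot,\lambda) = 0$ if and only if $\lambda$ lies on a wheel. The joint eigenspace of the invariant differential operators in $\CA_\lambda$ consists of Hecke eigenforms. It has dimension 1 if $\lambda$ does not lie on a wheel, and dimension at least 2 if it does.

\end{theorem}

\noindent We also describe $\CA_\lambda$ in terms of the dual group. Let $\fg_x$ be the $x$-eigenspace of $\ad \lambda$, and let $L \subset G$ be the centralizer of $\lambda$, a connected group with Lie algebra $\fl = \fg_0$. Consider the finite-dimensional $L$-modules
\begin{equation}
\label{eqn:xy}
X = \bigoplus_{\im \rho > 0} \fg_{\rho-1}^{\oplus m(\rho)}, \qquad Y = \bigoplus_{\im \rho > 0} \fg_{-\rho}^{\oplus m(\rho)}
\end{equation}
and the variety $\CM_\lambda = \{(e,x) \in \fg_1 \times X \ | \ [e,x] = 0\}$.

\begin{theorem}
\label{thm:geom}

The space $\CA_\lambda$ is isomorphic to the graded dual of the equivariant Borel-Moore homology $H^L_*(\CM_\lambda)$.

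\end{theorem}

\subsection{}

Several of our tools have appeared before. For $GL_n$, the key Proposition \ref{prop:coincide} is a local and additive form of the wheel theorem of \cite{N wheel}, proved there by the combinatorics of words. We replace words by a filtration indexed by nilpotent orbits, using the argument of Atiyah-Bott (\cite{AB}) and the geometry of \cite{V,KL}. Similar stratifications were applied to preprojective Hall algebras in \cite{D,SV}, and wheel conditions were deduced from supports in \cite{Z}.

\medskip

\noindent It is known that the zeros of $\Xi$ make no contribution to the $L^2$ spectrum spanned by the series $E$. See \cite{MW gl} for $GL_n$, and \cite{DHO,KO} in general; the latter paper also uses Springer fibers and equivariant characteristic classes. The role of zeros of Eisenstein series is discussed in \cite{H}. Our results concern all derivatives at all points $\lambda$, where the zeros of $\Xi$ do contribute. We do not treat ramified vectors, or cuspidal data on other parabolic subgroups.

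\subsection{} The paper is organized as follows.

\begin{itemize}[leftmargin=*]

\item In Section \ref{sec:eis}, we reduce Theorem \ref{thm:main} to the equality of two ideals in a polynomial ring (Proposition \ref{prop:coincide}).

\item In Section \ref{sec:orbits}, we prove this equality, as well as Theorem \ref{thm:geom}.

\item In Section \ref{sec:wheels}, we prove Theorems \ref{thm:gl} and \ref{thm:mult}, and work out the example in type $D_4$.

\end{itemize}

\noindent Cohomology is taken with complex coefficients. The Euler class $\eu(U)$ of a representation $U$ of a torus is the product of its weights. When $h$ is understood, $U^{(k)}$ denotes its $k$-eigenspace in $U$, and $U^{(\geq k)}$, $U^{(\leq k)}$ denote the corresponding sums of eigenspaces.

\section{Eisenstein series}
\label{sec:eis}

\noindent This Section translates relations into commutative algebra.

\subsection{}

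We need two results of Langlands (see \cite{L} and \cite[I.3.4, II.1.7, IV.1]{MW}).

\begin{itemize}[leftmargin=*]

\item The series $E$ is a meromorphic family of automorphic forms, whose constant term along $\bB$ is
\begin{equation}
\label{eqn:gk}
\sum_{w \in W} e^{\langle w\lambda + \delta, H(g) \rangle} \prod_{\alpha \in \Delta_+, \ w\alpha \notin \Delta_+} \frac {c(-\alpha(\lambda))}{c(\alpha(\lambda))}
\end{equation}
Here $c(-x)/c(x)$ is the usual ratio of the completed zeta function at $x$ and $x+1$. The constant terms along all other standard parabolic subgroups are orthogonal to cusp forms, and this property passes to derivatives and leading Laurent coefficients in $\lambda$.

\item An automorphic form with the latter property is zero as soon as its constant term along $\bB$ is zero.

\end{itemize}

\noindent For an entire function $\varphi$ on $\ft$, consider the following analogue of a shuffle product
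\begin{equation}
\label{eqn:upsilon}
\Upsilon(\varphi)(\lambda) = \sum_{w \in W} \varphi(w\lambda) \prod_{\alpha \in \Delta_+} c(\alpha(w\lambda))
\end{equation}
The summands only have simple poles along the root hyperplanes, and these cancel in the sum. So $\Upsilon(\varphi)$ is entire and $W$-invariant. Any given jet of $\Upsilon(\varphi)$ at $\lambda$ only depends on a finite jet of $\varphi$ along $W\lambda$.

\begin{proposition}
\label{prop:constant term}

The series $\CE$ is entire and $W$-invariant. A distribution $\ell$ is a relation if and only if $\ell(\Upsilon(\varphi)) = 0$ for all $\varphi$.

\end{proposition}

\begin{proof} By \eqref{eqn:gk}, the constant term of $\CE$ is
$$
e^{\langle \delta, H(g) \rangle} \Upsilon \left( e^{\langle \cdot, H(g) \rangle} \right)
$$
which is entire and $W$-invariant. If $\CE$ had a pole, its leading coefficient at a generic point of the polar divisor would be a non-zero form with zero constant term, contradicting the second bullet. The same bullet gives $W$-invariance, and shows that $\ell$ is a relation if and only if the distribution $\ell \circ \Upsilon$ kills $e^{\langle \cdot, y \rangle}$ for all $y \in \ft_\BR^*$. A distribution which kills all these exponentials is zero.
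\end{proof}

\subsection{}
\label{sub:local}

Fix $\lambda \in \ft$, and define $L, X, Y$ as in \eqref{eqn:xy}. The stabilizer of $\lambda$ in $W$ is the Weyl group $W_L$ of $L$. We expand functions near $\lambda$ as power series in the displacement from $\lambda$, and consider the graded ring
$$
R = \BC[\ft]^{W_L}
$$
The function $c$ has a simple pole at 0, a simple zero at 1, a zero of order $m(\rho)$ at each $\rho-1$, and no other zeros or poles. By \eqref{eqn:xi}, the involution $\rho \mapsto 1-\rho$ preserves $m(\rho)$ and exchanges the zeros in the upper and lower half-planes. So the zeros of $c$ are recorded by the $L$-module
$$
V = \fg_1 \oplus X \oplus Y
$$
For a Borel subalgebra $\fb \supset \ft$, let $V_\fb \subset V$ be obtained by intersecting each summand $\fg_x$ with $\fb$. The product of $c(\alpha)$ over the roots which are not in $\fb$ is equal, near $\lambda$, to an invertible power series times $\eu(V/V_\fb)/\eu(\fl/\fl \cap \fb)$. This leads us to the homogeneous $R$-linear maps
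\begin{equation}
\label{eqn:pi}
\pi_\fb : \BC[\ft] \rightarrow R, \qquad \pi_\fb(\varphi) = \sum_{w \in W_L} w \left[ \varphi \cdot \frac {\eu(V/V_\fb)}{\eu(\fl/\fl \cap \fb)} \right]
\end{equation}
Similarly, if $\lambda \in \Sigma_e$, then $D_e$ is equal near $\lambda$ to an invertible power series times
\begin{equation}
\label{eqn:small d}
d_e = \prod_{\alpha \in \Delta_e} \left( \alpha|_{\ft_e} \right)^{m(1+\alpha(\lambda))} \in \BC[\ft_e]
\end{equation}

\begin{definition}
\label{def:ideals}

Consider the following homogeneous ideals of $R$.

\begin{itemize}[leftmargin=*]

\item $\oCS$ is the sum of the images of $\pi_\fb$, over all Borel subalgebras $\fb \supset \ft$.

\item $\CS$ consists of those $F$ such that $d_e$ divides $F|_{\ft_e}$, for all aligned triples with $\lambda \in \Sigma_e$.

\end{itemize}

\end{definition}

\noindent The next result is the heart of the paper, and will be established in Section \ref{sec:orbits}.

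\begin{proposition}
\label{prop:coincide}

For every $\lambda \in \ft$, we have $\oCS = \CS$.

\end{proposition}

\begin{proof} \emph{of Theorem \ref{thm:main}:} If $\ell$ is supported on one $W$-orbit, then so is $\ell \circ \Upsilon$. By Proposition \ref{prop:constant term}, the space of relations is thus a direct sum over $W$-orbits. The same holds for the span of the functional equations and string relations. So we only consider distributions supported on $W\lambda$.

\medskip

\noindent A $W$-invariant germ along $W\lambda$ is the same thing as a $W_L$-invariant germ at $\lambda$. Therefore, the space of distributions on $W\lambda$ modulo functional equations is the graded dual $R^\vee$.

\medskip

\noindent Let us group the terms of \eqref{eqn:upsilon} by cosets $wW_L$. The Taylor series of $\Upsilon(\varphi)$ at $\lambda$ becomes
$$
\sum_\fb \pi_\fb(\varphi_\fb)
$$
where $\fb$ runs over representatives of the $W_L$-orbits of Borel subalgebras containing $\ft$. Each $\varphi_\fb$ is an invertible series times the germ of $\varphi \circ w$ at $\lambda$, and distinct $\fb$'s correspond to distinct points $w\lambda$. So the $\varphi_\fb$ can be prescribed independently, up to any order. Since the image of $\pi_\fb$ only depends on the $W_L$-orbit of $\fb$, we conclude that
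\begin{equation}
\label{eqn:dual}
\frac {\text{relations}}{\text{functional equations}} = \oCS^\perp \subset R^\vee, \qquad \CA_\lambda \cong \oCS^\vee
\end{equation}
On the other hand, modulo functional equations, any string relation can be moved to the point $\lambda$. The string relations at $\lambda$ for a given triple form the graded dual of $\BC[\ft_e]/(d_e)$. Their image in $R^\vee$ is the annihilator of the kernel of $R \rightarrow \BC[\ft_e]/(d_e)$. The intersection of these kernels is $\CS$, and all graded pieces are finite-dimensional. Hence the string relations span $\CS^\perp$, which equals $\oCS^\perp$ by Proposition \ref{prop:coincide}.
\end{proof}

\section{Nilpotent orbits}
\label{sec:orbits}

\noindent We keep $\lambda$ fixed, and identify $R$ with the equivariant cohomology $H^*_L = H^*_L(\fg_1)$. Our plan is to compare $\oCS$ and $\CS$ one $L$-orbit in $\fg_1$ at a time.

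\subsection{}
\label{sub:facts}

The following facts are standard (\cite{V,KL}).

\begin{enumerate}[leftmargin=*]

\item The group $L$ has finitely many orbits on $\fg_1$.

\item Any $e \in \fg_1$ is part of an $\fsl_2$-triple with $h \in \fl$ and $f \in \fg_{-1}$.

\item The stabilizer $L_e$ is the semidirect product of a unipotent group and the centralizer $C_e$ of the triple in $L$. It lies in the parabolic subgroup $P \subset L$ with Lie algebra $\fp = \fl^{(\geq 0)}$.

\end{enumerate}

\noindent The semisimple element $\nu = \lambda - \frac h2$ commutes with the triple. Choose a Cartan subalgebra of the centralizer of the triple in $\fg$ which contains $\nu$. Together with $h$, it spans a toral subalgebra of $\fl$, which can be conjugated into $\ft$ by $L$. Thus, every orbit contains an element $e$ of an aligned triple such that
$$
\lambda = \frac h2 + \nu, \qquad \nu \in \ft_e
$$
Conversely, the latter formula implies $e \in \fg_1$. From now on, we only consider such triples. The torus $T_e$ with Lie algebra $\ft_e$ is maximal in $C_e$, so
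$$
H^*_{L_e} = H^*_{C_e} = \BC[\ft_e]^{W_e}
$$
for a finite group $W_e$. We write $X^e$ for the kernel of $\ad e$ on $X$, and $N_e = \fg_1/[\fl,e]$ for the normal space to the orbit of $e$.

\begin{lemma}
\label{lem:weights}

In the ring $\BC[\ft_e]$, we have
\begin{equation}
\label{eqn:d as euler}
d_e = \pm \eu \left(X^{(\leq -1)} \right) \eu \left(Y^{(\leq -2)} \right) = \pm \eu(X/X^e)
\end{equation}
The polynomials $d_e$ and $\eu(N_e)$ are non-zero and coprime.

\end{lemma}

\begin{proof} An invariant form on $\fg$ identifies $Y^*$ with $\bigoplus_{\im \rho > 0} \fg_\rho^{\oplus m(\rho)}$. So we have a $T_e$-equivariant map
$$
\ad e : X \rightarrow Y^*
$$
which raises $h$-degrees by 2. By $\fsl_2$ theory, it is injective in degrees $\leq -1$ and surjective onto degrees $\geq 1$. This gives isomorphisms of $T_e$-modules
\begin{equation}
\label{eqn:iso}
\left(\fg_{\rho-1}^{(-1)}\right) \cong \left(\fg_{-\rho}^{(-1)} \right)^*, \qquad X/X^e \cong X^{(\leq -1)} \oplus \left(Y^{(\leq -2)} \right)^*
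\end{equation}
The two roots in any pair of Subsection \ref{sub:strings} have the same value of $m(1+\alpha(\lambda))$. Hence \eqref{eqn:small d} gives
$$
d_e^2 = \pm \eu \left((X \oplus Y)^{(\leq -2)} \right)^2 \eu \left((X \oplus Y)^{(-1)} \right)
$$
Both sides of \eqref{eqn:d as euler} are products of rational linear forms, so \eqref{eqn:d as euler} follows from \eqref{eqn:iso}.

\medskip

\noindent Now let us evaluate linear factors at $\nu \in \ft_e$. Those of $d_e$ take values of the form $\rho - 1 - \frac k2$ with $\Xi(\rho) = 0$, which are not real. The space $N_e$ is a quotient of $\fg_1^{(\leq 0)}$, so the linear factors of $\eu(N_e)$ take real values $1 - \frac k2 \geq 1$. Hence no factor is zero. No factor of $d_e$ is proportional to a factor of $\eu(N_e)$, since the ratio would have to be rational.
\end{proof}

\begin{proposition}
\label{prop:inclusion}

We have $\oCS \subseteq \CS$.

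\end{proposition}

\begin{proof} Fix $\fb \supset \ft$. Its $L$-orbit $\CB$, inside the variety of Borel subalgebras of $\fg$, is a copy of the flag variety of $L$. Let
$$
\CU \subset \fg_1, \qquad \CX \subset X, \qquad \CY \subset Y
$$
be the subbundles of the trivial bundles on $\CB$ whose fibers at $\fb'$ are the intersections with $\fb'$. We regard $\varphi \in \BC[\ft]$ as a class in $H^*_L(\CB)$. The localization formula turns \eqref{eqn:pi} into
$$
\pi_\fb(\varphi) = \int_\CB \varphi \cdot \eu(\fg_1/\CU) \eu(X/\CX) \eu(Y/\CY)
$$
To restrict this polynomial to $\ft_e$, we work $T_e$-equivariantly. Then $e$ is an invariant section of $\fg_1/\CU$, with zero locus $\CB_e = \{\fb' \in \CB \ | \ e \in \fb'\}$. So $\eu(\fg_1/\CU) \cap [\CB]$ is pushed forward from the localized Euler class in $H_*^{T_e}(\CB_e)$. It therefore suffices to show that
\begin{equation}
\label{eqn:goal}
d_e \quad \text{divides} \quad \eu(X/\CX) \eu(Y/\CY) \quad \text{in} \quad H^*_{T_e}(\CB_e)
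\end{equation}
The fiber of $(Y/\CY)^* \subset Y^*$ at $\fb'$ is the sum of the corresponding copies of $\fg_\rho \cap \fb'$. So on $\CB_e$, the map $\ad e$ sends $\CX$ to $(Y/\CY)^*$. Choose a $T_e$-equivariant projection $\mathrm{pr} : X \rightarrow X^e$. The map of vector bundles on $\CB_e$
$$
\CX \rightarrow X^e \oplus (Y/\CY)^*, \qquad x \mapsto (\mathrm{pr}(x), [e,x])
$$
is injective on every fiber. Its cokernel $\CC$ is thus a vector bundle, and we have
$$
[X/\CX] + [(Y/\CY)^*] = [X/X^e] + [\CC]
$$
in equivariant $K$-theory. Taking top Chern classes and applying \eqref{eqn:d as euler} yields \eqref{eqn:goal}.
\end{proof}

\subsection{}
\label{sub:filtration}

Suppose a linear algebraic group $M$ acts linearly on a vector space, with finitely many orbits $O_1,\dots,O_r$ listed in non-decreasing order of dimension. Then $U_k = O_k \cup \dots \cup O_r$ is open, and $O_k$ is closed in $U_k$. The equivariant cohomology of an orbit is the cohomology of a classifying space, so it lives in even degrees. By descending induction, the Gysin sequences break up into short exact sequences
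\begin{equation}
\label{eqn:gysin}
0 \rightarrow H^*_M(O_k) \rightarrow H^*_M(U_k) \rightarrow H^*_M(U_{k+1}) \rightarrow 0
\end{equation}
In particular, $H^*_M$ surjects onto every $H^*_M(U_k)$. We will use this twice.

\medskip

\noindent First, take the action of $L$ on $\fg_1$, and let $R_k$ be the kernel of $R \rightarrow H^*_L(U_{k+1})$. We obtain a filtration $0 = R_0 \subset \dots \subset R_r = R$ with
$$
R_k/R_{k-1} \cong H^*_{L_e}, \qquad e \in O_k
$$
The image $\sigma(F) \in H^*_{L_e}$ of an element $F \in R_k$ will be called its \textbf{symbol}. The self-intersection formula reads
\begin{equation}
\label{eqn:symbol}
F|_{\ft_e} = \eu(N_e) \cdot \sigma(F)
\end{equation}

\noindent Second, take the action of the centralizer $L_h \subset L$ of $h$ on $\fg_1^{(2)}$. It has finitely many orbits, by fact (1) applied to the element $\frac h2$ and the centralizer of $\nu$ in $G$. The orbit of $e$ is open because $[\fl^{(0)},e] = \fg_1^{(2)}$, and the stabilizer of $e$ is $C_e$. As $L_h$ is a Levi subgroup of $P$, we conclude that restriction is surjective:
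\begin{equation}
\label{eqn:onto}
H^*_P \twoheadrightarrow H^*_{L_e}
\end{equation}

\begin{proposition}
\label{prop:realize}

Let $e \in O_k$. Then $d_e \in H^*_{L_e}$, and every element of $d_e H^*_{L_e}$ is the symbol of an element of $\oCS \cap R_k$.

\end{proposition}

\begin{proof} Choose a regular $y \in \ft_\BR$. Let $\fb$ be the Borel subalgebra whose roots are those $\alpha$ for which
\begin{equation}
\label{eqn:lex}
\Big( -\re \alpha(\nu), \ \im \alpha(\nu), \ \alpha(h), \ \alpha(y) \Big)
\end{equation}
is lexicographically positive. Since $\nu$ acts on $\fg_x^{(j)}$ by the scalar $x - \frac j2$, we have the following.

\begin{itemize}[leftmargin=*]

\item On $\fl^{(j)}$, the first entry of \eqref{eqn:lex} is $\frac j2$. Hence $\fl \cap \fb \subseteq \fp$.

\item On $\fg_1^{(j)}$, the first three entries are $(\frac j2 - 1, 0, j)$. Hence $\fg_1 \cap \fb = \fg_1^{(\geq 2)}$.

\item For a zero $\rho$ of $\Xi$, the first entry on $\fg_{\rho-1}^{(j)}$ is $1 + \frac j2 - \re \rho$. By \eqref{eqn:xi}, it is positive for $j \geq 0$ and negative for $j \leq -2$.

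\item On $\fg_{\rho-1}^{(-1)}$ and $\fg_{-\rho}^{(-1)}$, the element $\nu$ acts by the opposite non-zero scalars $\pm(\rho - \frac 12)$. Hence one of these spaces lies in $\fb$, and the other meets $\fb$ trivially.

\end{itemize}

\noindent It follows that $V_\fb$ is stable under $P$. Let $Q$ be the $P$-module $(X \oplus Y)/(X \oplus Y)_\fb$. By the last two bullets, together with \eqref{eqn:d as euler} and \eqref{eqn:iso}, we have
$$
\eu(Q)|_{\ft_e} = \pm d_e
$$
Since $L_e \subseteq P$, this shows that $d_e \in H^*_{L_e}$.

\medskip

\noindent Now consider the proper map
$$
\mu : L \times_P \fg_1^{(\geq 2)} \rightarrow \fg_1
$$
The orbit $P \cdot e$ is open in $\fg_1^{(\geq 2)}$, because $[\fp,e] = \fg_1^{(\geq 2)}$. As $L_e \subseteq P$, the source of $\mu$ has a dense open orbit which maps isomorphically onto $O_k$. The complement of this orbit is $L$-stable of smaller dimension, so its image misses $O_k$. Thus $\mu$ has image $\overline{O}_k$, and is an isomorphism over $O_k$. For any $\psi \in H^*_P$, the class
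$$
F = \mu_*(\psi \cdot \eu(Q))
$$
therefore lies in $R_k$, and has symbol $\pm d_e \cdot \psi|_{\ft_e}$. By \eqref{eqn:onto}, these symbols exhaust $d_e H^*_{L_e}$. Finally, the localization formula on $L/P$ gives
$$
F = \frac 1{|W_{L_h}|} \sum_{w \in W_L} w \left[ \psi \cdot \frac {\eu(V/V_\fb)}{\eu(\fl/\fp)} \right] = \pi_\fb \left( \frac {\psi \cdot \eu(\fp/\fl \cap \fb)}{|W_{L_h}|} \right)
$$
so $F \in \oCS$.
\end{proof}

\begin{proof} \emph{of Proposition \ref{prop:coincide}:} By Proposition \ref{prop:inclusion}, it is enough to show that $\CS \cap R_k \subseteq \oCS$, which we do by induction on $k$. The case $k = 0$ is trivial. Let $F \in \CS \cap R_k$ and $e \in O_k$. By \eqref{eqn:symbol}, the polynomial $d_e$ divides $\eu(N_e) \sigma(F)$. By Lemma \ref{lem:weights}, it must divide $\sigma(F)$. The quotient is $W_e$-invariant, because both $\sigma(F)$ and $d_e \neq 0$ are. Thus
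$$
\sigma(F) \in d_e H^*_{L_e}
$$
and Proposition \ref{prop:realize} provides $F' \in \oCS \cap R_k$ with the same symbol. Then $F - F'$ lies in $\CS \cap R_{k-1}$, and the induction hypothesis applies.
\end{proof}

\noindent Along the way, we have shown that the symbols of the elements of $\CS \cap R_k$ form exactly the ideal $d_e H^*_{L_e}$.

\begin{proof} \emph{of Theorem \ref{thm:geom}:} By \eqref{eqn:dual} and Proposition \ref{prop:coincide}, it suffices to prove that the push-forward
$$
\iota : H^L_*(\CM_\lambda) \rightarrow H^L_*(\fg_1 \times X) = R
$$
is an isomorphism onto $\CS$. The refined pull-back of a class on $\CM_\lambda$ to the fiber over $e$ is a $T_e$-equivariant class on $X^e$. Its push-forward to $X$ is a multiple of $\eu(X/X^e) = \pm d_e$, so the image of $\iota$ lies in $\CS$.

\medskip

\noindent Over the orbit $O_k$, the variety $\CM_\lambda$ is a vector bundle with fiber $X^e$. The parity argument that gave \eqref{eqn:gysin} then endows $H^L_*(\CM_\lambda)$ with a filtration whose subquotients are the $H^*_{L_e}$. The map $\iota$ respects the filtrations, and acts on the $k$-th subquotient as multiplication by $\pm d_e \neq 0$. So $\iota$ is injective, and its image has the same symbols as $\CS$. Therefore, its image is $\CS$.
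\end{proof}

\begin{remark}

Only \eqref{eqn:xi} and \eqref{eqn:gk} were used about the zeta function. So the proofs also apply to the Eisenstein series induced from powers of the norm, over any number field whose Dedekind zeta function has no zero in the real interval $(0,1)$. In the presence of such a zero, the proof of Lemma \ref{lem:weights} breaks down, and we make no claim.

\end{remark}

\section{Wheels}
\label{sec:wheels}

\noindent We now make Theorem \ref{thm:main} explicit in several ways.

\subsection{}

Let $\fg = \mathfrak{gl}_n$, and let $e$ have Jordan blocks of sizes $n_1 \geq \dots \geq n_t$. Up to permutation, $\Sigma_e$ consists of the points whose coordinates form the progressions
$$
S_a = \left\{ w_a + \frac {n_a-1}2, \ w_a + \frac {n_a-3}2, \ \dots, \ w_a - \frac {n_a-1}2 \right\}, \qquad a \in \{1,\dots,t\}
$$
with arbitrary midpoints $w_a$. Let $S_a'$ be obtained from $S_a$ by removing its last element. We claim that, up to a non-zero constant,
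\begin{equation}
\label{eqn:d type a}
D_e = \prod_{a < b} D_{ab}, \qquad \text{where} \quad D_{ab} = \prod_{z \in S_a'} \prod_{z' \in S_b} \Xi(z-z')
\end{equation}
Indeed, the roots within one progression contribute non-zero constants to \eqref{eqn:def d}. For $a < b$, let $x = w_a - w_b$, and let $p(\kappa)$ be the number of pairs $(z,z') \in S_a \times S_b$ with $z - z' = x + \kappa$. By the functional equation of $\Xi$, the exponent of $\Xi(x+\kappa)$ in \eqref{eqn:def d} is
$$
p(\kappa) \ \text{ if } \kappa > 0, \qquad p(\kappa-1) \ \text{ if } \kappa \leq 0
$$
Since $n_a \geq n_b$, the last element of $S_a$ occurs in no pair with $\kappa > 0$, and the first element occurs in no pair with $\kappa < 0$. The former fact shows that $D_{ab}$ has the same exponents for $\kappa > 0$. The latter shows the same for $\kappa \leq 0$, after replacing $z$ by $z-1$.

\begin{proof} \emph{of Theorem \ref{thm:gl}:} The identities \eqref{eqn:cubic} say that $F = \CE$ has the property
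\begin{equation}
\label{eqn:wheel}
\Xi(s_1-s_3) \quad \text{divides} \quad F|_{s_1 = s_2+1}
\end{equation}
which holds by \eqref{eqn:d type a} for the minimal nilpotent orbit. By the duality in the proof of Theorem \ref{thm:main}, we need to show that a symmetric germ $F$ along $W\lambda$ which satisfies \eqref{eqn:wheel} is divisible by $D_e$ on every $\Sigma_e$.

\medskip

\noindent Fix $a < b$. Specialize $n_a$ of the variables of $F$ to $S_a$, and leave the others free. By \eqref{eqn:wheel} and symmetry, the result is divisible by $\Xi(z-s)$ for every $z \in S_a'$ and every free variable $s$. These factors are pairwise coprime, since no two zeros of $\Xi$ differ by a non-zero integer. So the result is divisible by their product. Specializing the remaining variables shows that $D_{ab}$ divides $F|_{\Sigma_e}$. The various $D_{ab}$ are functions of the non-proportional linear forms $w_a - w_b$, so they are pairwise coprime. Hence their product divides $F|_{\Sigma_e}$.
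\end{proof}

\subsection{}

We return to an arbitrary group $\bG$.

\begin{proof} \emph{of Theorem \ref{thm:mult}:} By \eqref{eqn:dual} and Proposition \ref{prop:coincide}, evaluation at $\lambda$ is a relation if and only if $\CS \neq R$. This happens if and only if some $d_e$ has positive degree. By \eqref{eqn:d as euler}, it is equivalent to $[\fg_1,X] \neq 0$. The latter means that there are roots $\alpha, \beta$ with $\alpha(\lambda) = 1$ and $\beta(\lambda) = \rho-1$, whose sum is a root, for some zero $\rho$ with $\im \rho > 0$. The three roots $\alpha, \beta, -\alpha-\beta$ then form a wheel. All wheels arise in this way, up to replacing $\rho$ by $1-\rho$.

\medskip

\noindent Invariant differential operators and Hecke operators act on $\CE$ as multiplication by $W$-invariant entire functions of $\lambda$, and the former give all of $\BC[\ft]^W$. The completion of $\BC[\ft]^W$ at $\lambda$ is the completion of $R$ at its graded maximal ideal $\fm$. So the joint eigenspace in $\CA_\lambda \cong \CS^\vee$ is
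$$
(\CS/\fm\CS)^*
$$
and the Hecke operators act on it by scalars. Its dimension is the minimal number of generators of $\CS$.

\medskip

\noindent It remains to show that $\CS$ is a non-zero ideal which can only be principal if $\CS = R$. Choose $\fb$ containing all the roots with $\re \alpha(\lambda) > 0$. Then $V_\fb = \fg_1$, so \eqref{eqn:pi} gives $\eu(X \oplus Y) \in \CS$. The opposite Borel subalgebra gives $\eu(\fg_1) \in \CS$. These two elements are coprime, because the linear factors of the first are non-real at $\lambda$, while those of the second are equal to 1. A single generator of $\CS$ would divide both, so it would be constant.
\end{proof}

\noindent For example, take $\bG = GL_3$ and $\lambda = (1,0,\rho)$. In the local coordinates $u = s_1-s_2-1$ and $v = s_3-s_2-\rho$, we have $\CS = (u,v^{m(\rho)})$. So every zero of $\Xi$ gives a two-dimensional space of Hecke eigenforms with the same eigenvalues.

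\subsection{}
\label{sub:d4}

Let $\fg$ be of type $D_4$, with simple roots $\alpha_0,\alpha_1,\alpha_2,\alpha_3$, where $\alpha_0$ is the central one. Let $\rho = \frac 12 + 14.13\ldots i$ be the first zero of $\Xi$, which is simple and lies on the critical line. Define $\lambda$ by
$$
\alpha_1(\lambda) = \alpha_2(\lambda) = \alpha_3(\lambda) = 1, \qquad \alpha_0(\lambda) = \rho-2
$$
The positive roots take the values $1, \rho-2, \rho-1, \rho, \rho+1, 2\rho-1$ at $\lambda$. Hence $L = T$, and the weights of $\fg_1$, $X$, $Y$ are respectively
$$
\alpha_i, \qquad \alpha_0+\alpha_i, \qquad -\alpha_0-\alpha_i-\alpha_j \qquad \quad (1 \leq i \neq j \leq 3)
$$
The orbits in $\fg_1$ are indexed by the subsets $J \subseteq \{1,2,3\}$, and $\ft_e$ is cut out by $\alpha_i = 0$ for $i \in J$. Formula \eqref{eqn:d as euler} gives, up to sign,
$$
d_e = \begin{cases} 1 &\text{if } J = \varnothing \\ (\alpha_0+\alpha_2)(\alpha_0+\alpha_3) &\text{if } J = \{1\} \\ \alpha_0(\alpha_0+\alpha_3) &\text{if } J = \{1,2\} \\ \alpha_0^3 &\text{if } J = \{1,2,3\} \end{cases}
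$$
and similarly for the other subsets. Let $\partial_0$ be the derivative with respect to $\alpha_0$, with $\alpha_1,\alpha_2,\alpha_3$ fixed. The last line yields the relation
\begin{equation}
\label{eqn:d4}
\partial_0^2 \, \CE(g,\lambda) = 0
\end{equation}
Now consider the following quadric in the displacement from $\lambda$
$$
F = \alpha_0^2 + \alpha_0(\alpha_1+\alpha_2+\alpha_3) + \alpha_1\alpha_2+\alpha_2\alpha_3+\alpha_3\alpha_1
$$
As $\lambda$ is regular, $F$ extends to a $W$-invariant germ along $W\lambda$. It satisfies the divisibility conditions for all $J \neq \{1,2,3\}$, and in particular it vanishes on all six wheels through $\lambda$. However, $\partial_0^2 F = 2$. Therefore, \eqref{eqn:d4} does not follow from the functional equations and the string relations of the other nilpotent orbits. So the wheels determine where $\CE$ vanishes, but in general they do not determine all of its relations.

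\end{document}
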